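# The Ground State Energy of the Dilute Bose Gas to All Orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state energy density of the three-dimensional Bose gas in the thermodynamic limit has a complete asymptotic expansion at low density. Relative to the leading term, it is a power series in $\sqrt{\rho a^3}$ and $\rho a^3\log(\rho a^3)$. This holds for every fixed bounded, repulsive, radial potential of finite range, with no assumption of weak coupling.

## 1 Introduction

The theory of the dilute Bose gas that began with Bogoliubov [B] predicts an infinite series for the ground state energy. Rigorous work has dealt with this series one term at a time. Here we prove that the whole series exists.

We consider $N$ bosons on the torus $\Lambda=(\mathbb R/L\mathbb Z)^3$, with Hamiltonian
$$H_N=-\sum_{i=1}^N\Delta_i+V,\qquad V=\sum_{i<j}v(X_i-X_j),$$
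ground state $\Psi>0$ and ground state energy $E_N$. The energy density
$$e(\rho)=\lim_{L\to\infty,\ N/L^3\to\rho}E_N/L^3$$
exists, is convex, and is the same for Dirichlet boundary conditions [R]. The scattering length is $a=(8\pi)^{-1}\int vf$, where $-2\Delta f+vf=0$ and $f\to1$ at infinity.

With $Y=\rho a^3$, the predicted series begins
$$e(\rho)=4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}Y^{1/2}+8\Big(\frac{4\pi}3-\sqrt3\Big)Y\log Y+\text{const}\cdot Y+\dots\Big).\tag{1.1}$$
The second term is due to Lee, Huang and Yang [LHY], and the third to Wu, Hugenholtz–Pines and Sawada [W, HP, S]. The fourth involves three-body scattering [BN2, T]. From a renormalization group argument, Braaten and Nieto [BN1, Eq. (8)] concluded that the general term is $Y^{n/2}$ times a polynomial in $\log Y$. They found the degrees $0,0,1,1,2$ for $n=0,\dots,4$.

The first term was proved by Dyson [D] and Lieb and Yngvason [LY]. The second was first reached for soft, density dependent potentials, by Giuliani and Seiringer [GS] and, as a lower bound in a wider regime, by Brietzke and Solovej [BS]. For fixed potentials the upper bound is in [YY, BCS, BBCOS] and the lower bound in [FS]. The third term is known as an upper bound [BOSS] and in the Gross–Pitaevskii limit [COSS]. Expansions to all orders are known for mean-field systems [P, BPS], which have a spectral gap. In infinite volume, perturbation theory has been controlled order by order [Be], but without a bound on the remainder. Proofs of condensation in the thermodynamic limit have recently appeared [O]; we do not use condensation.

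**ASSUMPTION 1.** *The potential $v$ is bounded, measurable, non-negative, radial and compactly supported, and $\int v>0$.*

**THEOREM 1.1.** *Under Assumption 1 there are real numbers $c_{nk}$, depending only on $v$, such that for every $J$, as $Y=\rho a^3\to0$,*
$$\boxed{\ e(\rho)=4\pi a\rho^2\Big(\sum_{n=0}^J\ \sum_{0\le k\le n/2}c_{nk}\,Y^{n/2}(\log Y)^k+o(Y^{J/2})\Big).\ }$$

The bound $k\le n/2$ agrees with the degrees found in [BN1]. The first two terms of (1.1) hold under Assumption 1 by [FS, BCS], so in particular
$$e(\rho)=4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}Y^{1/2}+c_{21}Y\log Y+c_{20}Y+O(Y^{3/2}|\log Y|)\Big).$$

*Remark on the coefficients.* The proof produces each $c_{nk}$ from finitely many infrared convergent Feynman integrals, whose vertices come from few-body problems. We do not evaluate them. In particular, we do not identify $c_{21}$ with Wu's value, which is a lower bound for it by [BOSS]. Hard cores are not covered.

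The method is to expand the logarithm of the wave function, as in the formal theories of Bogoliubov–Zubarev [BZ] and Feenberg [F]. We construct a function $U$ for which $e^UH_Ne^{-U}$ is constant, up to any prescribed power of $\rho$, on configurations of nearly uniform density. Collisions are treated exactly. The phonon propagator always comes with a gradient, so the absence of a gap costs only powers of $\log L$. We then show that neither the ground state nor the diffusion with drift $-2\nabla U$ sees the other configurations.

## 2 Reduction to a Local Statement

By scaling we assume that $v$ is supported in the unit ball. Put
$$\varepsilon=\rho^{1/2},\qquad \xi=1/\varepsilon .$$
It suffices to find the expansion on one short range of densities at a time, with coefficients that may depend on the range.

**THEOREM 2.1 (Local expansion).** *For each $J\ge1$ there are $P$ and $C$ with the following property. Let $\mathcal V$ be the span of the functions $\varepsilon^n(\log\varepsilon)^k$ with integers $|n|\le P$ and $0\le k\le J/2$. For every small $\varepsilon_0$ there is $F\in\mathcal V$ such that*
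$$|e(\varepsilon^2)-F(\varepsilon)|\le C\varepsilon_0^{J+9/2}\qquad(\varepsilon_0\le\varepsilon\le4\varepsilon_0).$$

*Proof of Theorem 1.1.* Let $M=J+9/2$, and let $F_i$ correspond to $\varepsilon_i=2^{-i}$. Then $F_{i+1}-F_i=O(\varepsilon_i^M)$ on $[\varepsilon_i,2\varepsilon_i]$. Rescale this interval to $[1,2]$ and use the equivalence of norms on $\mathcal V$. The coefficient of $\varepsilon^n(\log\varepsilon)^k$ in $F_{i+1}-F_i$ is then $O(\varepsilon_i^{M-n}i^J)$.

For $n<M$ the coefficients of $F_i$ therefore converge at this rate. For $n>M$ they are themselves $O(\varepsilon_i^{M-n}i^J)$. Hence
$$e(\varepsilon^2)=\sum_{n<M}\sum_{k\le J/2}b_{nk}\varepsilon^n(\log\varepsilon)^k+O(\varepsilon^M|\log\varepsilon|^{2J}).$$
Asymptotic expansions are unique, so $b_{nk}$ does not depend on $J$. It vanishes for $n<4$, because $0\le e\le C\rho^2$. The choice $J=\max(n-4,1)$ shows that it vanishes for $k>(n-4)/2$. ∎

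We shall work in a box of polynomial size. Let $\mu_N=E_N-E_{N-1}$. Since $E_N$ is also the lowest eigenvalue without the symmetry restriction, adding a particle in the constant function gives
$$0\le\mu_N\le CN/L^3.\tag{2.1}$$

**CONDITION 1.** *The numbers $0<\tau\le1/10$ and $K\ge3$ are fixed, and $\varepsilon$ is small. The lengths $R$ and $L$ are comparable to $\varepsilon^{-1+\tau}$ and $\varepsilon^{-K}$. Moreover $\rho=N/L^3$ and $\mu_{N+1}\ge\mu_N-\rho^2$.*

By (2.1), the last inequality holds for at least one of any $C/\rho$ consecutive values of $N$. We assume Condition 1 from now on and set
$$\sigma=\varepsilon^{\tau/400},\quad r=\sigma R,\quad r_0^3=\varepsilon^{\tau^2}/\rho,\quad\lambda=R^{-2},\quad\alpha=1-2\tau,\quad\alpha'=1-\tau/2,\quad\gamma=\alpha'-\alpha .$$
The length scales are $1\ll r_0\ll\rho^{-1/3}\ll r\ll R\ll\xi\ll L$. They have the following roles.

- Balls of radius $r_0$ will contain boundedly many particles.
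- The density will be uniform on the scale $r$.
- Below $R$ we solve few-body problems. Above $R$ we use Bogoliubov theory, whose natural scale is the healing length $\xi$.

The following inequalities hold up to constant factors:
$$\begin{gathered}r_0^{-3}R^{3-\alpha}\le\varepsilon^{\tau^2},\qquad \xi R^{-1-\gamma}+\xi\rho R^{2-\alpha'}\le\varepsilon^{\tau/3},\qquad\rho R^{4-2\alpha'}\le\varepsilon^\tau,\\(\sigma^2\rho R^3)^{-1}\le\varepsilon^{1-4\tau},\qquad\rho^{-2}r^{-5}+\rho^{-1}r^{-3}\le\varepsilon^{1/4}.\end{gathered}\tag{2.2}$$

*Notation.* Constants $C,c$ are independent of $\varepsilon$, and $A\lesssim B$ means $A\le C|\log\varepsilon|^CB$. A quantity is $O(\varepsilon^\infty)$ if it is $O(\varepsilon^M)$ for all $M$. We write $\langle x\rangle=1+|x|$. Let $\varphi\ge0$ be a fixed smooth radial bump function, rescaled to have support in the ball $B_r$ and integral 1, with $\varphi\ge cr^{-3}$ on $B_{r/2}$. Put
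$$\mathcal M=\sum_i\delta_{X_i},\qquad\nu=\mathcal M-\rho\,dx,\qquad n(x)=\sum_i\varphi(x-X_i).$$

Section 3 shows that the ground state has uniform density. Sections 4 and 5 construct $U$, and Section 6 shows that it determines $E_N$. Section 7 analyzes the dependence on $\rho$. Theorem 2.1 is proved in Section 8.

## 3 A Priori Bounds on the Density

### 3.1 Correlation Functions

Let $a_x$ be the annihilation operator, and put $V_x=\sum_jv(x-X_j)$. All wave functions may be taken real. The first lemma uses a differential inequality of the type in [HO]. It does not need Condition 1.

**LEMMA 3.1 (Low energy states are dilute).** *Let $\rho$ be small, $L\ge\xi^2$ and $N\le2\rho L^3$. Every unit vector $\Xi$ in the range of $\mathbb 1(H_N\le E_N+\rho)$ satisfies*
$$\|a_{x_1}\cdots a_{x_k}\Xi\|\le C_k\rho^{k/2},\qquad\|\nabla_xa_x\Xi\|\le C\rho .$$

*Proof.* Let $\psi(x)=a_{x_1}\cdots a_{x_k}\Xi$, and let $A_k=\sup_{x,\Xi}\|\psi(x)\|^2$, which is finite. Apply the annihilation operators to $(H_N-E_N)\Xi$ and pair with $\psi(x)$. By (2.1),
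$$-\tfrac12\Delta\|\psi\|^2+\|\nabla\psi\|^2+\langle\psi,V_{x_1}\psi\rangle\le C\rho A_k.\tag{3.1}$$
Let $\mathcal N_B$ count the particles in a ball $B$ of radius $\xi$, and let $M_k=\sup_{B,\Xi}\langle\mathcal N_B^k\rangle$. The mean value inequality on balls of radius $c\xi$ gives $A_k\le C\xi^{-3k}M_k$. Integrating (3.1) against a cutoff then gives
$$\int_{(2B)^k}\|\nabla\psi\|^2+\langle\psi,V_{x_1}\psi\rangle\le C\rho M_k.\tag{3.2}$$

Cover $B$ by cubes $Q$ of volume $(D\rho)^{-1}$. For $y\in Q$, the Sobolev inequality applied to $u$ minus its mean yields
$$\int_Qu^2\le C|Q|\int_{3Q}|\nabla u|^2+v(\cdot-y)u^2 .$$
Now count $k$-tuples of distinct particles in $B$. Those for which the cube of $x_1$ contains a particle outside the tuple contribute at most $CD^{-1}M_k$, by (3.2). The others number at most $CD\rho\xi^3\mathcal N_B^{k-1}$. For large $D$ we get $M_k\le C\rho\xi^3M_{k-1}$, which proves the first bound.

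For $k=1$ and $H'=H_{N-1}-E_{N-1}\ge0$ we have
$$\psi=\int_0^\infty e^{-t(H'+\rho)}e^{t\Delta}\big[a_x(H_N-E_N)\Xi+(\mu_N+\rho)\psi-V_x\psi\big]dt .$$
The first two terms in the bracket are $O(\rho^{3/2})$. Also $|\langle V_x\psi(x),V_y\psi(y)\rangle|\le C\rho^3+C\rho^2(v*v)(x-y)$. Thus $\nabla e^{t\Delta}$ of the bracket has norm at most $C\rho^{3/2}t^{-1/2}+C\rho\min(t^{-1/2},t^{-5/4})$. Integration in $t$ gives the second bound. ∎

### 3.2 Uniformity of the Density

**THEOREM 3.2 (Uniform density).** *In the ground state, $\sup_x|n(x)-\rho|<\sigma\rho$ with probability $1-O(\varepsilon^\infty)$.*

Put $\delta=\varepsilon^{\tau/4}$. Let $\tilde\vartheta=a|x|^{-1}*\varphi$ and $\vartheta=1-f-\tilde\vartheta$. By Newton's theorem $\vartheta$ is supported in $B_r$. It satisfies $|\vartheta|\le C\langle x\rangle^{-1}$, $|\nabla\vartheta|\le C\langle x\rangle^{-2}$, and
$$2\Delta\vartheta+v(1-\vartheta)=8\pi a\varphi+v\tilde\vartheta .$$
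Set $D_x=\sum_j\vartheta(x-X_j)$.

For $k\in\{N,N+1\}$, a function $\zeta(x)$ with values in the range of $\mathbb 1(H_{k-1}\le E_{k-1}+\varepsilon^{1/16}\rho)$ is *admissible* if $\|\zeta\|+\xi\|\nabla\zeta\|+\xi^2\|\Delta\zeta\|\le C$. We regard it as a $k$-particle function. A vector $\psi$ is *dilute* if $\|a_{y_1}\cdots a_{y_j}\psi\|\le C_j\rho^{j/2}$ for all $j\ge0$. In that case $\|n(x)\psi\|\le C\rho$ and $\|D_x\psi\|\le C\delta$.

**LEMMA 3.3 (Adding a particle).** *For admissible $\zeta$ and dilute $\psi$,*
$$\big\langle\psi,[(H_k-E_k)(1-D)\zeta](x)\big\rangle=\big\langle\psi,(-\Delta-\mu_k+8\pi a\,n(x))\zeta(x)\big\rangle+O(\delta\rho).$$
*Consequently,*
$$\int\langle\zeta,(-\Delta-\mu_k+8\pi a\,n)\zeta\rangle\,dx\ge-C\delta\rho\,|\operatorname{supp}\zeta|.\tag{3.3}$$

*Proof.* With $H'=H_{k-1}-E_{k-1}$, the two vectors paired with $\psi$ differ by
$$H'\zeta-D(-\Delta-\mu_k+H')\zeta+\sum_j(v\tilde\vartheta)(x-X_j)\zeta-\sum_{i\ne j}v(x-X_i)\vartheta(x-X_j)\zeta+2\nabla_xD\cdot\nabla_x\zeta+2\sum_j\nabla_jD\cdot\nabla_j\zeta .$$
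By Lemma 3.1 the six pairings are bounded by $C\rho$ times $\varepsilon^{1/16}$, $\rho r^2$, $1/r$, $\rho r^2$, $r/\xi$ and $r/\xi$. For instance, the last one is at most $2\int|\nabla\vartheta(x-y)|\,\|a_y\psi\|\,\|\nabla_ya_y\zeta\|\,dy$. For (3.3), take $\psi=(1-D_x)\zeta(x)$ and use $H_k\ge E_k$. ∎

Let $\Pi=\mathbb 1(H_N\le E_N+\varepsilon^{1/8}\rho)$.

**LEMMA 3.4 (Density in low energy states).** *For every unit vector $\Xi$ in the range of $\Pi$ we have $\langle(n(0)-\rho)^2\rangle_\Xi\le C\rho^2\delta^{1/40}$.*

*Proof.* Write $\mu=\mu_N$, $q(x)=\mu-8\pi a\,n(x)$ and $H'=H_{N-1}-E_{N-1}$. Let
$$\psi(x)=\rho^{-1/2}a_x\Xi,\qquad Z(x)=\mathbb 1(H'\le\varepsilon^{1/16}\rho)\psi(x).$$
Lemma 3.1 and the equation for $a_x\Xi$ show that $Z$ is admissible.

*Step 1: $Z$ approximates $\psi$.* Let $A=a(\varphi(x-\cdot))$ and $H=H_N-E_N$, extended to Fock space with the same constant $E_N$. Then
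$$\langle A^*HA+AHA^*\rangle=\langle[A^*,[H,A]]\rangle+\langle A^*AH+HAA^*\rangle\le C(r^{-5}+\rho r^{-3}+\varepsilon^{1/8}\rho^2).$$
By Condition 1 the left side is at least $\langle A\Xi,H'A\Xi\rangle-C\rho^3$. So the expectation of $H'$ in $\varphi*\psi$ is at most $C\varepsilon^{1/8}\rho$. Since $\|\psi-\varphi*\psi\|\le Cr/\xi$, we obtain $\|\psi-Z\|\le C\delta$. Averaging over $x$ with $\varphi$ now gives
$$\langle Z(x),BZ(x)\rangle=\rho^{-1}\langle n(x)B\rangle+O(\delta)\qquad\text{for }B=1\text{ and }B=n(y)/\rho.\tag{3.4}$$
Apply Lemma 3.3 with the dilute vector $\psi(x)$ and integrate. For admissible $\zeta$ this gives
$$\int\langle Z,(-\Delta-q)\zeta\rangle=O(\delta\rho|\operatorname{supp}\zeta|).\tag{3.5}$$

*Step 2: large balls.* Let $\eta$ be a smooth cutoff, equal to 1 on $B_\ell$ and supported in $B_{2\ell}$, with $\ell\ge\xi$. Insert $\zeta=\eta^2Z$ in (3.5). By (3.4),
$$8\pi a\rho\langle Z,qZ\rangle=\langle\mu q-q^2\rangle+O(\delta\rho^2).$$
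Inequality (3.3) with $k=N+1$ and $\zeta=\eta\Xi$ gives $\int\eta^2\langle q\rangle\le C(\ell+\delta\rho\ell^3)$. Therefore
$$\int_{B_\ell}\|\nabla Z\|^2+\rho^{-1}\langle q^2\rangle\le C(\ell+\delta\rho\ell^3).\tag{3.6}$$

*Step 3: small balls.* We test stability against translations, as in Liouville theorems for stable solutions [AC]. Let $Z_h,q_h$ be the translates by $h$, where $|h|\le\ell'\le\ell$, and put $Z'=Z_h-Z$. In the sense of (3.5),
$$(-2\Delta-q-q_h)Z'=(q_h-q)(Z_h+Z).$$
By (3.4), the pairing of the right side with $Z'$ is $-(8\pi a\rho)^{-1}\langle(q_h-q)^2\rangle+O(\delta\rho)$. Apply (3.3) to $\eta Z'$, once with $q$ and once with $q_h$. Together with (3.6) this gives
$$\rho^{-1}\int_{B_\ell}\langle(q_h-q)^2\rangle\le C\int|\nabla\eta|^2\|Z'\|^2+C\delta\rho\ell^3\le C\Big(\frac{\ell'^2}\ell+\delta\rho\ell^3\Big).$$
Choose $\ell'=\xi\delta^{-1/20}$ and $\ell=\xi\delta^{-1/5}$. Average over $h$ and use (3.6) on $B_{2\ell'}$. The mean of $\langle q^2\rangle$ over $B_\xi$ is then at most $C\rho^2\delta^{1/10}$.

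By (3.4) we also have $\langle(q(x)-q(0))^2\rangle\le C\rho^2(|x|/\xi+\delta)$. Averaging over $|x|\le\xi\delta^{1/40}$ yields $\langle q(0)^2\rangle\le C\rho^2\delta^{1/40}$. The case $\Xi=\Psi$, where $\langle n\rangle=\rho$, bounds $(\mu-8\pi a\rho)^2$ by the same quantity. ∎

*Proof of Theorem 3.2.* We use Agmon's method [Ag]. Let $F=|n(0)/\rho-1|$. By Lemma 3.4, $\|\mathbb 1(F\ge\sigma/4)\Pi\|\le1/2$. Let $\Theta$ increase linearly from 0 to 1 between $s$ and $s'$, where $\sigma/4\le s<s'\le\sigma/2$. Then
$$\tfrac34\varepsilon^{1/8}\rho\,\|\Theta(F)\Psi\|^2\le\langle\Theta(F)\Psi,(H_N-E_N)\Theta(F)\Psi\rangle=\langle\Theta'(F)^2|\nabla F|^2\rangle_\Psi .$$
Since $|\nabla\varphi|^2\le Cr^{-5}\varphi$, we have $|\nabla F|^2\le C\rho\varepsilon^{1/4}$ where $F\le1$. Thus
$$\mathbb P(F\ge s')\le C\varepsilon^{1/8}(s'-s)^{-2}\,\mathbb P(F\ge s).$$
Iterating over any fixed number of equal steps gives $\mathbb P(F\ge\sigma/2)=O(\varepsilon^\infty)$. A union bound over a polynomially fine grid of points $x$ finishes the proof. ∎

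## 4 The Few-Body Problem

For $U\in W^{2,p}(\Lambda^N)$, the *local energy* is
$$\mathcal E(U)=e^UH_Ne^{-U}=\Delta U-|\nabla U|^2+V .$$
We now introduce a class of functions in which the equation $\mathcal E(U)=\text{const}$ can be solved by iteration.

### 4.1 Terms and Norms

A *block* is a tuple $S=(x_1,\dots,x_n)$ with $n\ge2$. Set $d(S)=\min(R,\min_{i<j}\langle x_i-x_j\rangle)$ and
$$w(S)=\sum_{\text{trees on }S}\ \prod_{\text{edges }ij}\langle x_i-x_j\rangle^{-\alpha}\big(1+|x_i-x_j|/R\big)^{-p},$$
where $p$ is a large integer. Let $w'$ be the same weight with $\alpha'$ in place of $\alpha$. The largest summand comes from a minimal spanning tree, and such a tree contains a closest pair. We also have
$$w'(S)\le d(S)^{-\gamma}w(S),\qquad w(S)w(S')\le Cw(S\cup S')\quad\text{if }S\cap S'\neq\emptyset.\tag{4.1}$$

A *term* is a function of the configuration of the form
$$\sum_{S_1}\cdots\sum_{S_b}\int f(S_1,\dots,S_b;y_1,\dots,y_q)\,d\nu(y_1)\cdots d\nu(y_q),$$
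with a translation invariant kernel $f$. Each $S_j$ runs over tuples of distinct particles, and different blocks may overlap. The $S_j$ are *block slots* and the $y_i$ are *density slots*. We denote a term and its kernel by the same letter.

Let $d=\min_jd(S_j)$, with $d=R$ if $b=0$. At each point, let $[f]$ be the supremum of $|f|$ plus $d^{1/2}$ times its $C^{1/2}$ seminorm, both taken on the ball of radius $d/10$ around that point.

Divide $\Lambda$ into equal cubic cells of side between $R$ and $2R$. The position of a block is its first point. For a list $\mathbf Q$ of cells, one for each slot, the *envelope* $\mathcal K_s(\mathbf Q)$ is the least number such that
$$R^{|\kappa|}[\partial_y^\kappa f]\le\mathcal K_s(\mathbf Q)\,(R/d)^s\prod_jw(S_j),\qquad|\kappa|\le p,$$
whenever the slots have their positions in $\mathbf Q$. For $s=0,1,2$ define
$$\|f\|_s=L^{-3}(\rho R^3)^{b+q}\sigma^q\sum_{\mathbf Q}\mathcal K_s(\mathbf Q).$$

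We use the following conventions.

- For a finite sum of terms we add the norms. A constant $L^3e$ has norm $|e|$.
- Without blocks the index $s$ is irrelevant, and we omit it.
- Inside a norm, $\nabla$ is the gradient of the kernel in all its variables.
- An inequality between norms means that, for each large $p$ on the left, it holds with some $p$ on the right.

We also fix a large integer $n_*$. Terms containing a block of more than $n_*$ points are *discarded* as soon as they arise, and $\equiv$ denotes equality up to such terms. In the construction below there are finitely many of them, each with $\|\cdot\|_2\lesssim1$.

**LEMMA 4.1 (Heat flow on trees).** *Suppose that $|f|\le\mathcal K(\mathbf Q)(R/d)^s\prod w(S_j)$. Put $\mathcal K^*(\mathbf Q)=\sum_{\mathbf Q'}(1+\operatorname{dist}(\mathbf Q,\mathbf Q')/R)^{-p}\mathcal K(\mathbf Q')$, and let $\Delta$ act on all variables of the kernel.*

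*(a) If $s=2$ and $\mathcal U$ is a Lipschitz function with $|\mathcal U|\le C$, then*
$$|(\lambda-\Delta+2\nabla\mathcal U\cdot\nabla)^{-1}f|\le CR^2\mathcal K^*\prod w(S_j).$$

*(b) If $s=0$ and $t\le R^2$, then $|e^{t\Delta}f|\le C\mathcal K^*\prod w(S_j)$, with each $\langle x\rangle^{-\alpha}$ in $w$ replaced by $(\langle x\rangle+\sqrt t)^{-\alpha}$. In particular,*
$$\int_0^{R^2}|e^{t\Delta}f|\,dt\le CR^2(d/R)^\alpha\mathcal K^*\prod w(S_j).$$

*The same holds with $w'$ and $\alpha'$.*

*Proof.* After multiplication by $e^{-2\mathcal U}$, the operator in (a) is uniformly elliptic and in divergence form. The heat kernel of such an operator is bounded by that of $Ce^{Ct\Delta}$ [Ar]. By the maximum principle, the resolvent is bounded by $C\int_0^\infty e^{-c\lambda t}e^{t\Delta}dt$.

Part of the Gaussian and of $e^{-c\lambda t}$ gives a factor $e^{-c|x-x'|/R}$. This factor handles $\mathcal K$ and the weights $(1+|x|/R)^{-p}$. What remains of $f/R^2$ is bounded by a finite sum of expressions $(\lambda+\langle x_{e_0}\rangle^{-2})\prod_e\langle x_e\rangle^{-\alpha}$. Here $e$ runs over the edges of one tree in each block, and $e_0$ is one of these edges.

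Use the edge vectors and the slot positions as coordinates, and bound the Gaussian by a product of Gaussians. For $0<\theta<3$ and $t\le L^2$ we have $e^{t\Delta}\langle x\rangle^{-\theta}\le C(\langle x\rangle+\sqrt t)^{-\theta}$. Larger times are suppressed by $e^{-c\lambda t}$. Now (a) follows from
$$\int_0^\infty(\langle x\rangle+\sqrt t)^{-2-\alpha}dt\le C\langle x\rangle^{-\alpha}.$$
The same argument gives the first claim in (b). For the second, gain the factor $(d/\sqrt t)^\alpha$ on the shortest edge. ∎

### 4.2 The Short Range Correlations

We solve the following equation on $\Lambda^n$, for $n\le n_*$:
$$\lambda U_n=\Delta U_n-|\nabla U_n|^2+V.\tag{4.2}$$
For $\psi=e^{-U_n}$ it reads $-\Delta\psi+V\psi+\lambda\psi\log\psi=0$. The constant 1 is a supersolution, and $\exp(-(\lambda-\Delta)^{-1}V)$ is a subsolution. Monotone iteration starting from 1 gives a symmetric, translation invariant solution with
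$$0\le U_n\le(\lambda-\Delta)^{-1}V\le C.\tag{4.3}$$
Define cluster functions $u(S)$ by $U_n(x)=\sum_{S\subset x,\,|S|\ge2}u(S)$.

**LEMMA 4.2 (Tree decay).** *For every $p$ we have $[u]+d[\nabla u]\le Cw'(S)$.*

*Proof.* On a ball of radius comparable to $d$ we have $|\Delta\psi|\le Cd^{-2}$. Hence $[\nabla U_n]\le C/d$. Möbius inversion of (4.2) gives
$$\big(\lambda-\Delta+2\nabla(U_n-\tfrac12u(S))\cdot\nabla\big)u(S)=v\,\mathbb 1_{n=2}-\sum_{\substack{S'\cup S''=S\\S',S''\ne S}}\nabla u(S')\cdot\nabla u(S'').$$
Only intersecting $S',S''$ contribute. By induction the right side is at most $Cd^{-2}w'(S)$. The function $U_n-u/2$ is bounded, by (4.3). Lemma 4.1(a) and interior $W^{2,p}$ estimates give the claim. ∎

Let $U_0$ be the sum of $u(S)$ over all sets of $2$ to $n_*$ particles. Then
$$\mathcal E(U_0)\equiv\lambda U_0.\tag{4.4}$$
Regard $U_2$ as a function of the relative coordinate, and set
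$$g=\lambda\int U_2,\qquad\chi=g^{-1}\lambda\,e^{2R^2\Delta}U_2 .$$
By (4.3) we have $g\le\int v$. Also $g\ge\lambda\int U_2e^{-U_2}=\int ve^{-U_2}\ge c$. So $\chi$ is an even probability density, smooth and rapidly decaying on the scale $R$. Given $R$ and $L$, none of $u$, $g$, $\chi$ depends on $\rho$.

### 4.3 Differentiation of Terms

Let $\mathcal L_0=\Delta-2\nabla U_0\cdot\nabla$ on $\Lambda^N$. By the Leibniz rule, a term $c$ satisfies
$$\mathcal L_0c=\mathbf Lc+\operatorname{Loop}c+\operatorname{Drift}c .$$

- $\mathbf L$ applies $\mathcal L_0$ to each block slot and $\Delta_y$ to each density slot.
- $\operatorname{Loop}$ collects the cross terms of the Laplacian between two different slots.
- $\operatorname{Drift}$ is the action of $-2\nabla U_0\cdot\nabla$ on a density slot, which turns that slot into a block.

We also write $\Gamma(c,c')=\sum_i\nabla_ic\cdot\nabla_ic'$.

In $\operatorname{Loop}$ and $\Gamma$ two slots are *contracted*, that is, forced to share a particle. Two blocks become their union. A density variable contracted with a block is set equal to one of its points. Two density variables become one variable integrated against $\mathcal M=\rho+\nu$, and this gives two terms.

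**LEMMA 4.3 (Contractions).** *We have*
$$\|\operatorname{Loop}c\|_2\lesssim\varepsilon^{1-4\tau}\|\nabla^2c\|_2,\qquad\|\operatorname{Drift}c\|_2\lesssim\sigma\xi^{-1}\|\nabla_yc\|_0,\qquad\|\Gamma(c,c')\|_2\lesssim\frac{\|\nabla c\|_1\|\nabla c'\|_1}{\sigma^2\rho}.$$

*Proof.* A contraction can only decrease $d$, and the weights combine by (4.1). Two slots, each of weight at least $\sigma\rho R^3$, are replaced by one of weight at most $\rho R^3$. This gives the factor $(\sigma^2\rho R^3)^{-1}$, and the first bound follows from (2.2).

For $\Gamma$, translation invariance shows that fixing the cell of one slot reduces the sum of an envelope by a factor $CR^3/L^3$. The relative position of the two contracted slots is summed using the decay of $w$.

For $\operatorname{Drift}$, use $[\nabla u]\le Cd^{-1-\gamma}w\le CR^{-1-\gamma}(R/d)^2w$. Replacing a density slot by a block costs $\sigma^{-1}$, and $\sigma^{-1}R^{-1-\gamma}\le\sigma/\xi$. ∎

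### 4.4 Removal of the Blocks

Write $|||c|||=R^{-2}\|c\|_0+R^{-1}\|\nabla c\|_1+\|\nabla^2c\|_2$.

**LEMMA 4.4 (Short range step).** *(a) For every term $f$ there are finite sums of terms $c,h,f'$, with no blocks in $h$, such that*
$$f+\mathbf Lc\equiv h+f',\qquad|||c|||+\|h\|\lesssim\|f\|_2,\qquad\|f'\|_2\lesssim R^{-\gamma}\|f\|_2 .$$

*(b) There is a sum $c_0$ of terms with a single block slot such that $|||c_0|||\lesssim\rho R^{-2-\gamma}$ and*
$$\lambda U_0+\mathcal L_0c_0\equiv g\sum_{i<j}\chi(X_i-X_j)+f',\qquad\|f'\|_2\lesssim\rho^2\varepsilon^{2\tau/3}.$$

*Proof.* (a) *Step 1: inverting $\lambda-\mathbf L$.* The part of $\mathbf L$ that preserves the block sizes is $\Delta-2\nabla\mathcal U\cdot\nabla$, with $\mathcal U=\sum_jU_{|S_j|}(S_j)$. It commutes with $\partial_y$. By Lemma 4.1(a) and Schauder estimates on the scale $d$, its resolvent at $\lambda$ is bounded from $\|\cdot\|_2$ to $|||\cdot|||$.

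The rest of $\mathbf L$ enlarges a block. By (4.1) it is bounded from $|||\cdot|||$ to $\|\cdot\|_2$. The Neumann series stops, because large blocks are discarded. We obtain an operator $G$ with
$$f+\mathbf LGf\equiv\lambda Gf=:f_1,\qquad|||Gf|||+\|f_1\|_0\lesssim\|f\|_2 .$$

*Step 2: smoothing.* Let $c'=\int_0^{R^2}e^{t\Delta}f_1\,dt$ and $f_2=e^{R^2\Delta}f_1$, so that $f_1+\Delta c'=f_2$ as kernels. Lemma 4.1(b) and Schauder estimates give
$$[c']+d[\nabla c']+d^2[\nabla^2c']\le CR^2(d/R)^\alpha\mathcal K^*\prod w .$$
The kernels of $f'=(\mathbf L-\Delta)c'$ are products $\nabla u\cdot\nabla c'$. They are bounded by $C(R/d)^2(d/R)^\alpha d^{-\gamma}\mathcal K^*\prod w$, and $(d/R)^\alpha d^{-\gamma}\le R^{-\gamma}$. Put $c=Gf+c'$.

*Step 3: conversion.* The kernel $f_2$ is smooth on the scale $R$ in all variables. By Lemma 4.1(b) it carries a factor $R^{-\alpha(n-1)}$ for each block of $n$ points. Use inclusion–exclusion to write each block sum as integrals against $\mathcal M$, and insert $\mathcal M=\rho+\nu$. This gives $h$. A block of $n$ points changes the norm by a factor at most $C(\rho R^{3-\alpha})^{n-1}\le C$.

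(b) Apply Steps 2 and 3 to $f_1=\lambda U_0$, using the weight $w'$. The kernels of $c_0=c'$ and their scaled derivatives are bounded by $C(d/R)^{\alpha'}w'\le CR^{-\gamma}w$. Moreover
$$[\nabla u\cdot\nabla c_0]\le Cd^{-2-2\gamma}(d/R)^{\alpha'}w\le Cd^{-2}R^{-2\gamma}w .$$
These terms have norm $\lesssim\rho R^{-2-2\gamma}\lesssim\rho^2\varepsilon^{2\tau/3}$. The two-point part of $f_2$ is $g\chi$. After conversion, the other parts have norm $\lesssim\rho R^{-2}(\rho R^{3-\alpha'})^2\lesssim\rho^2\varepsilon^\tau$. ∎

## 5 An Approximate Ground State

### 5.1 The Quadratic Part

Define the Fourier multipliers
$$m^2=2g\rho,\qquad\omega(k)=|k|\sqrt{k^2+m^2},\qquad\beta(k)=\omega(k)-k^2 .$$
Then $m$ is comparable to $1/\xi$. The substitution $s=m^2\sin^2\theta$ shows that
$$\beta(k)=\frac1\pi\int_0^{m^2}\frac{k^2}{k^2+s}\sqrt{\frac{m^2-s}s}\,ds.\tag{5.1}$$

Let $\|\cdot\|_{\rm op}$ be the total variation of the convolution kernel on $\Lambda$. We have $\|\nabla(s-\Delta)^{-1}\|_{\rm op}\le C\min(s^{-1/2},L)$, and hence
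$$\|\beta\|_{\rm op}\le m^2,\qquad\|\beta k/k^2\|_{\rm op}\lesssim m.\tag{5.2}$$

By (5.1), $\omega$ is a Bernstein function of $k^2$. So $e^{-t\omega}$ is an average of heat operators $e^{s\Delta}$ with $s\ge t$. The average of $s^{-1/2}$ equals $2\pi^{-1/2}\int_0^\infty e^{-t\omega(k)}dk\le C/(mt)$. Therefore
$$\int_0^\infty\|\nabla e^{-t\omega}\|_{\rm op}dt\lesssim\xi,\qquad\|\nabla^2e^{-t\omega}\|_{\rm op}+\|\nabla e^{-t\omega}\|_{\rm op}^2\le Ct^{-1}e^{-ct/L^2}.\tag{5.3}$$
Finally, $1-\hat\chi(k)=ik\cdot\hat{\jmath}(k)$, where $\jmath$ is a vector measure of mass at most $CR$ that decays rapidly on the scale $R$.

The Bogoliubov pair function is
$$U_B=\frac12\iint u_B(y-y')\,d\nu(y)\,d\nu(y'),\qquad\hat u_B=\frac{\beta\hat\chi}{2\rho k^2},\qquad\hat u_B(0)=0 .$$
From (5.1) we get $\xi^{-1}\|\nabla U_B\|+\|\nabla^2U_B\|\lesssim\sigma^2\rho^2$. Since $2k^2\beta+\beta^2=m^2k^2$,
$$\tfrac12g\hat\chi-k^2\hat u_B-\rho k^2\hat u_B^2=\frac{\beta^2\hat\chi(1-\hat\chi)}{4\rho k^2}.\tag{5.4}$$
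By (5.2) the right side has $\|\cdot\|_{\rm op}\lesssim R/\xi$.

**LEMMA 5.1 (First approximation).** *We have $\mathcal E(U_0+c_0+U_B)\equiv L^3e_0+f_1$, where $\|f_1\|_2\lesssim\sigma^3\rho^2$ and*
$$e_0=\tfrac12g\rho^2-\tfrac12g\rho\chi(0)-\rho\Delta u_B(0).$$

*Proof.* By (4.4) the local energy is
$$\lambda U_0+\mathcal L_0c_0+\mathcal L_0U_B-\Gamma(c_0+U_B,c_0+U_B).$$
Use Lemma 4.4(b), and write the pair sum as $\frac12g\iint\chi\,d\nu\,d\nu$ plus a constant. That constant and $\operatorname{Loop}U_B$ make up $L^3e_0$.

The terms quadratic in $\nu$ from the pair sum, $\mathbf LU_B$ and $\Gamma(U_B,U_B)$ combine to (5.4). By Lemma 4.3, the cubic part of $\Gamma(U_B,U_B)$ and $\operatorname{Drift}U_B$ have norm $\lesssim\sigma^3\rho^2$. So do $\Gamma(c_0,U_B)$ and $\Gamma(c_0,c_0)$, because $\|\nabla c_0\|_1\lesssim\rho\xi^{-1}\varepsilon^{\tau/3}$. ∎

### 5.2 The Iteration

**LEMMA 5.2 (Linear step).** *For every finite sum of terms $f$ there are a number $e$ and finite sums of terms $c=c_{\rm s}+c_{\rm l}$ and $f'$ such that*
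$$f+\mathcal L_0c-2\Gamma(U_B,c)\equiv L^3e+f',\qquad\|f'\|_2\lesssim\sigma\|f\|_2 .$$
*The part $c_{\rm l}$ has no blocks, and*
$$|e|+|||c_{\rm s}|||+L^{-2}\|c_{\rm l}\|+\xi^{-1}\|\nabla c_{\rm l}\|+\|\nabla^2c_{\rm l}\|\lesssim\|f\|_2 .$$

*Proof.* Take $c_{\rm s}$ and $h$ from Lemma 4.4(a), and let $L^3e$ be the constant in $h$. By Lemma 4.3, the terms $\operatorname{Loop}c_{\rm s}$, $\operatorname{Drift}c_{\rm s}$ and $\Gamma(U_B,c_{\rm s})$ have norm $\lesssim\sigma\|f\|_2$. For the last of these the gain is $R/\xi$.

Consider a term of $h$ with $q\ge1$ slots. Set
$$c_{\rm l}=\Omega^{-1}h,\qquad\Omega=\omega(k_1)+\dots+\omega(k_q).$$
We omit the Fourier mode in which all $k_i$ vanish. It contributes nothing, since $\nu(\Lambda)=0$.

Convolution with a finite measure is bounded in our norms by a constant times its total variation. The bounds on $c_{\rm l}$ thus follow from $\Omega^{-1}=\int_0^\infty e^{-t\Omega}dt$ and (5.3). For $\nabla^2c_{\rm l}$ and $t\le R^2$, let the derivatives fall on $h$.

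In $2\Gamma(U_B,c_{\rm l})$, the part in which the contracted variable is integrated against $\rho$ equals $\sum_i\beta(k_i)\hat\chi(k_i)c_{\rm l}$. Subtracting it from $h+\mathbf Lc_{\rm l}$ leaves
$$\sum_i\beta(k_i)(1-\hat\chi(k_i))c_{\rm l}.$$
This has norm $\lesssim m^2R\|\nabla c_{\rm l}\|\lesssim(R/\xi)\|h\|$. The part integrated against $\nu$ has norm $\lesssim\sigma\|h\|$. So have $\operatorname{Loop}c_{\rm l}$ and $\operatorname{Drift}c_{\rm l}$. ∎

Now start with $W_0=c_0$. For $j\ge1$, apply Lemma 5.2 to $f_j$ to obtain $e_j,c_j,f_j'$. Set
$$W_j=W_{j-1}+c_j,\qquad f_{j+1}=f_j'-2\Gamma(W_{j-1},c_j)-\Gamma(c_j,c_j).$$
By induction and Lemma 4.3, $\|\nabla W_j\|_1\lesssim\sigma^3\rho/\xi$ and $\|f_j\|_2\lesssim\sigma^{j+2}\rho^2$. We stop after a fixed number $j_*$ of steps and have proved the following.

**THEOREM 5.3 (Approximate solution).** *Let $U=U_0+U_B+W_{j_*}$ and $e_*=e_0+\dots+e_{j_*}$. Then*
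$$\mathcal E(U)\equiv L^3e_*+f_{j_*+1},\qquad|e_j|+\|f_j\|_2\lesssim\sigma^{j+2}\rho^2\quad(j\ge1).$$
*Moreover $W_{j_*}=W_{\rm s}+W_{\rm l}$, where $W_{\rm l}$ has no blocks and*
$$R^{-1}\|W_{\rm s}\|_0+\|\nabla W_{\rm s}\|_1\lesssim\varepsilon^{\tau/3}\rho/\xi,\qquad\|\nabla W_{\rm l}\|\lesssim\sigma^3\rho/\xi,\qquad\|W_{\rm l}\|\lesssim L^2 .$$

## 6 Energy in a Single Box

Choose $n_0$ such that $N(\rho r_0^3)^{n_0-1}\le L^{-12}$. We use three sets of good configurations.

- In $\mathcal G_1$: $\sup|n-\rho|<\sigma\rho$, and every ball of radius $2r_0$ contains fewer than $n_0$ particles.
- In $\mathcal G_2$: $\sup|n-\rho|<2\sigma\rho$, and every ball of radius $r_0$ contains fewer than $n_0$ particles.
- In $\mathcal G_3$: $\sup|n-\rho|<3\sigma\rho$, and every ball of radius $r_0$ contains fewer than $2n_0$ particles.

Moving every particle by at most 1 takes $\mathcal G_1$ into $\mathcal G_2$. Moving at most $n_0$ particles arbitrarily takes $\mathcal G_2$ into $\mathcal G_3$.

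**LEMMA 6.1 (Pointwise bounds).** *If $n_*$ and $j_*$ are large enough, then on $\mathcal G_3$*
$$|\mathcal E(U)-L^3e_*|\le R^{-2},\qquad|U|\le L^7,\qquad|\nabla_iU|\le C .$$
*If $X,X'\in\mathcal G_3$ differ only in particle $i$, then $|U(X)-U(X')|\le C(1+|X_i-X_i'|/R)$.*

*Proof.* Sum one edge factor of $w$ over one endpoint. The result is at most $C(1+r_0^{-3}R^{3-\alpha})\le C$. Hence
$$\sum_{S\ni i}w(S)\le C,\tag{6.1}$$
and a block slot in a given cell contributes at most $C\rho R^3$.

For density slots, write $\nu=(n-\rho)+\operatorname{div}\mathcal J$. The vector measure $\mathcal J$ has mass at most $Cr\rho R^3$ in each cell. So a density slot contributes at most $C\sigma\rho R^3$ per cell. It follows that a term $f$ has absolute value at most $CR^2L^3\|f\|_2$.

In a tree on $k$ particles, the edges shorter than $r_0/k$ form components with fewer than $2n_0$ points. There are thus at least $k/(2n_0)-1$ longer edges. Each longer edge sums to at most $C(r_0^{-\alpha}+r_0^{-3}R^{3-\alpha})\le C\varepsilon^{\tau^2}$. For large $n_*$, the discarded terms are therefore smaller than any given power of $\varepsilon$. The same holds for $f_{j_*+1}$ if $j_*$ is large. This proves the first two bounds.

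Suppose now that one slot is tied to a given particle. The same summation bounds the term by
$$C\|f\|_0/(\sigma\rho).\tag{6.2}$$
Use (6.1) for $U_0$. Use (6.2) for $W_{\rm s}$ and for the gradients of $W_{\rm s}$, $W_{\rm l}$ and $U_B$, noting that $\|\cdot\|_0\le R\|\cdot\|_1$. This gives the bound on $\nabla_iU$. Changing $X$ to $X'$ in one slot at a time gives the last claim. ∎

**THEOREM 6.2 (Energy in the box).** *With these choices, $|E_N-L^3e_*|\le1$.*

### 6.1 The Lower Bound

Let $\Theta=\min(1,\operatorname{dist}(X,\mathcal G_2^c))$. By Lemma 3.1 and Theorem 3.2, the set $\mathcal G_1^c$ has probability at most $CL^{-12}$ in the ground state. Completing the square gives
$$E_N\|\Theta\Psi\|^2+\|\Psi\nabla\Theta\|^2=\langle\Theta\Psi,H_N\Theta\Psi\rangle=\|(\nabla+\nabla U)\Theta\Psi\|^2+\int\mathcal E(U)\Theta^2\Psi^2 .$$
Hence $E_N\ge L^3e_*-1$.

### 6.2 The Upper Bound

We have no control of $e^{-U}$ outside $\mathcal G_3$, so we cannot use it directly as a trial state. Instead we consider the diffusion
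$$dX_i=-2\nabla_iU\,dt+\sqrt2\,dB_i,$$
started from independent uniform positions. Its law $\mathbb P$ has the density
$$\exp\Big(U(X(0))-U(X(t))+\int_0^t(\mathcal E(U)-V)\,ds\Big)\tag{6.3}$$
with respect to the law $\mathbb P_0$ without drift. Let $T_*$ be the exit time from $\mathcal G_2$, and let $T=L^{10}$.

**LEMMA 6.3 (Survival).** *We have $\mathbb P(T_*>T)\ge1/2$.*

This lemma completes the proof of Theorem 6.2. Indeed, by (6.3), Lemma 6.1 and the Feynman–Kac formula,
$$\tfrac12\le e^{2L^7+T(L^3e_*+R^{-2})}L^{-3N}\langle1,e^{-TH_N}1\rangle\le e^{2L^7+T(L^3e_*+R^{-2}-E_N)}.$$

To prove Lemma 6.3, we first compare a few particles with free ones.

**LEMMA 6.4 (Tagged particles).** *Let $X(0)\in\mathcal G_2$ be given, and let $t\le R^2$. Let the event $\mathcal A$ depend only on the paths, up to time $t$, of a set $I$ of at most $n_0$ particles. Then*
$$\mathbb P(\mathcal A,\ T_*>t)\le C\,\mathbb E_0\Big[\mathbb 1_{\mathcal A}\exp\Big(C\sum_{i\in I}|X_i(t)-X_i(0)|/R\Big)\Big].$$

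*Proof.* Condition on the other paths. We may assume that some choice of the tagged paths stays in $\mathcal G_2$. Then every choice stays in $\mathcal G_3$. By Lemma 6.1, the density (6.3) is a function of the other paths times
$$\exp\Big(-\int_0^tV_I\,ds+O\Big(1+\sum_{i\in I}|X_i(t)-X_i(0)|/R\Big)\Big).$$
Here $V_I\ge0$ contains the interactions that involve $I$. We have
$$\mathbb E_0\int_0^tV_I\,ds\le C\int_0^{R^2}\big((1+s)^{-3/2}+r_0^{-3}\big)ds\le C .$$
By Jensen's inequality the conditional normalization is at least $c$. ∎

*Proof of Lemma 6.3.* Consider a time grid of spacing $\varepsilon$. The drift is bounded before $T_*$. Up to probability $O(\varepsilon^\infty)$, no particle therefore moves more than 1 during a step. It suffices to show that, for each $t\le T$,
$$\mathbb P(T_*>t,\ X(t)\notin\mathcal G_1)\le CL^{-12}.$$

*Clusters.* Apply Lemma 6.4 on $[t-R^2,t]$ to every set of $n_0$ particles. On $\mathcal G_2$, the sum over all particles of a Gaussian of width $R$, including the exponential weight, is at most $C\rho$. So the probability of finding $n_0$ particles in some ball of radius $2r_0$ is at most $CN(\rho r_0^3)^{n_0-1}$. For $t<R^2$, the uniform initial distribution gives the same bound.

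*Density.* Fix $x$, and let $h_s=e^{-(t-s)\omega}\varphi(x-\cdot)$. By Itô's formula,
$$n_t(x)-\rho=\nu_0(h_0)+M_t+\int_0^t\Big[\nu_s(\beta h_s)-2\sum_i\nabla_iU\cdot\nabla h_s(X_i)\Big]ds,\tag{6.4}$$
where $M$ is a martingale. We estimate the right side on $\{T_*>t\}$, up to events of probability $O(\varepsilon^\infty)$.

Let $\|h\|_*=\int\sup_{B(y,r)}|h|\,dy$. On $\mathcal G_2$,
$$\mathcal M(|h|)\le C\rho\|h\|_*,\qquad|\nu(h)|\le C\rho(\sigma\|h\|_*+r\|\nabla h\|_*).$$
By (5.3), $\int\|\nabla h_s\|_*ds\lesssim\xi$ and $\int\|\nabla^2h_s\|_*ds\lesssim1$.

Bernstein's inequality for the initial configuration gives $|\nu_0(h_0)|\le\sigma\rho/2$. The quadratic variation of $M$ up to $T_*$ is $\lesssim\rho\xi r^{-4}\lesssim\rho^2\varepsilon^{1/2}$. Hence $|M_t|\le\sigma^2\rho$.

For $U_B$ we have $\nabla_iU_B=A(X_i)$, where $A=\nabla u_B*\nu$ and $|A|+R|\nabla A|\lesssim\sigma/\xi$. Together with $\nu(\beta h)$, it contributes
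$$\nu(\beta(1-\hat\chi)h)-2\nu(A\cdot\nabla h)$$
to the integrand. The time integral of this is $\lesssim\rho(R/\xi+\sigma^2)\lesssim\sigma^2\rho$.

Derivatives in the density slots of $W_{\rm s}+W_{\rm l}$ give a drift $\lesssim\sigma^2/\xi$, by (6.2). They also contribute $\lesssim\sigma^2\rho$.

There remain the derivatives in the block slots of $U_0+W_{\rm s}$. These are small only on time average. Cut $[0,t]$, starting from $t$, into windows of length $R^2$, the last one possibly shorter. For two free particles, the integral of $\langle X_i-X_j\rangle^{-1-\alpha}$ over a window has mean at most $CR^{1-\alpha}$, for all starting points. By Khasminskii's lemma it has an exponential tail on this scale. By Lemma 6.4 we may thus assume that, in every window,

- this integral is $\lesssim R^{1-\alpha}$ for every pair, and likewise with $\alpha'$;
- no particle moves more than $R\log R$.

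In $w(S)/d(S)$, keep the shortest edge and sum over the other points as in (6.1). For each window and each cell $Q$ we obtain
$$\int\sum_{S\text{ at }Q}\frac{w(S)}{d(S)}\,ds\lesssim(\rho R^3)^2R^{1-\alpha}=R^2\cdot\rho R^3\cdot\rho R^{2-\alpha}.$$
Since $\rho R^{2-\alpha}\le1/R$, the factor $R/d$ in $\|\nabla W_{\rm s}\|_1$ costs nothing on average. For $U_0$ use the version with $\alpha'$, and (2.2). A window therefore contributes
$$\lesssim\frac{\varepsilon^{\tau/3}\rho}\xi\,R^2\sum_QR^3\sup_{\text{window}\times Q}|\nabla h| .$$

To sum over the windows we use (5.3), with three losses. Passing from the scale $r$ to $R$ costs $\sigma^{-3}$. The supremum over a window costs $\sigma^{-2}$, since $\|\omega\varphi\|_*\le Cr^{-2}$. In the window ending at $t$, the gradient falls on $\varphi$ and costs $\sigma^{-1}$. The total is $\lesssim\sigma^{-6}\varepsilon^{\tau/3}\rho\le\sigma^2\rho$.

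Thus (6.4) is at most $3\sigma\rho/4$ in absolute value. A union bound over a polynomially fine grid of points $x$ completes the proof. ∎

## 7 Dependence on the Density

Fix $R$, $L$ and $n_*$. Each $e_j$ is a finite sum of *diagrams*. A diagram is obtained from copies of $u$ and $\chi$ by operations of three kinds.

1. Operations independent of $\rho$. These are $G$, the heat flows, differentiation, multiplication by $\nabla u$, contraction, conversion of blocks, convolution with $\jmath$, and integration of a slot.
2. Multiplication by an integer power of $\rho$.
3. The multipliers
$$\beta(k),\qquad\beta(k)k/k^2,\qquad k_i/\Omega(k_1,\dots,k_q),\tag{7.1}$$
acting on density slots. They are set to zero where the denominator vanishes.

No other multiplier occurs, because $U_B$ and $c_{\rm l}$ enter the remainders only through their gradients. The number of operations in a diagram of $e_j$ is bounded in terms of $j$ alone, if a conversion with its integrations and powers of $\rho$ counts as one.

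We attach a connected graph to each diagram. Every slot sits at a vertex, and each copy of $u$ or $\chi$ starts as a single vertex. A multiplier moves each slot on which it acts to a new vertex, joined to the old one by an oriented edge. A contraction identifies the vertices of its two slots. All other operations leave the graph unchanged. Let $l$ be the number of independent cycles.

**LEMMA 7.1 (Power counting).** *A diagram with $l$ cycles has absolute value $\lesssim\rho^2\varepsilon^{(1-4\tau)l}$.*

*Proof.* Measure $\|f\|_2$, $\xi^{-1}\|\nabla c\|_1$ and $\|\nabla^2c\|_2$ in units of $\sigma^2\rho^2$. In these units $f_1$, $\nabla c_0$ and the derivatives of $U_B$ have size $\lesssim1$, and their graphs have no cycles. Each step of Lemma 5.2 is bounded, and $\Gamma$ is bounded by the product of the sizes. Only $\operatorname{Loop}$ can create a cycle. It creates at most one, and it gains $\varepsilon^{1-4\tau}$. ∎

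**LEMMA 7.2 (Momentum representation).** *A diagram of $e_j$ with $l$ cycles equals*
$$\rho^s\int_{\mathbb R^{3l}}A(\mathbf p)\,h(\mathbf p,mR)\,d\mathbf p+O(\varepsilon^{-C_j}L^{-1/2}).$$
*Here $s$ is an integer. The function $h(\mathbf p,m)$ is a product of at most $C_j$ multipliers (7.1), evaluated at linear combinations $k_e$ of $p_1,\dots,p_l$. The function $A$ is independent of $\rho$, and every Schwartz seminorm of $\rho^sA$ is $O(\varepsilon^{-C_j})$. The exponent $C_j$ does not depend on $K$ or $n_*$.*

*Proof.* Replace each multiplier by translations of its slots, with one vector $z_e\in\Lambda$ for each edge. Let $\mathcal D(z)$ be the resulting number. It is $\rho^s$ times a function independent of $\rho$. By multilinearity, the diagram is the integral of $\mathcal D$ against the convolution kernels of the multipliers.

We claim that each intermediate kernel has two properties.

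(i) It is unchanged if, for any vectors $t_v$ indexed by the vertices, the slots at $v$ are moved by $t_v$, and $z_e$ is moved by $t_{v'}-t_v$ for each edge $e$ from $v$ to $v'$.

(ii) For every $p$, its envelope times $(\rho R^3)^{b+q}\sigma^q$ is $O(\varepsilon^{-C_j}(1+\mathfrak d/R)^{-p})$. Here
$$\mathfrak d=\min_{(t_v)}\Big(\sum_{\text{slots}}|\text{position}-t_{\text{its vertex}}|+\sum_e|z_e-t_{v'}+t_v|\Big).$$

Both hold at the start. They are preserved by translations, tensor products and contractions. The other operations of the first kind commute with separate translations of the slots, which gives (i).

As for (ii), those operations replace an envelope by an average like $\mathcal K^*$, or sum it over the cell of an integrated slot. Such a sum converges while another slot remains, because the graph is connected. The last integration gives the factor $L^3$. The estimates of Section 4 bound each operation by a fixed power of $1/\varepsilon$. In particular conversion costs only a constant, whatever the size of the block. This proves the claim. A derivative in $z_e$ is a derivative in a density slot, so it costs $R^{-1}$.

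By (i), $\mathcal D$ depends only on the signed sums $Z_1,\dots,Z_l$ of the $z_e$ along the fundamental cycles of a spanning tree. By (ii) it is smooth and rapidly decaying in $Z/R$. Use a partition of unity to write it as the periodization of a Schwartz function. Poisson summation and the homogeneity of (7.1) then express the diagram as a Riemann sum for the stated integral, with mesh $2\pi R/L$.

Put $m'=mR$. Omit the forms $k_e$ that vanish identically. If such a form occurs in a numerator, the diagram is zero. Otherwise $\omega(k)\ge m'|k|$ and $|\nabla\omega|\le C\omega/|k|$ give
$$|h|\le Cm'^{-C_j},\qquad|\nabla h|\le Cm'^{-C_j}/\min_e|k_e| .$$
Treat separately the region where some $|k_e|\le(R/L)^{1/2}$. This gives the stated error, after enlarging $C_j$. ∎

## 8 Proof of Theorem 2.1

We use two lemmas that are proved in the appendix.

**LEMMA 8.1 (Finite size).** *If $\rho=N/L^3$ is small and $L\ge\xi^2$, then $|E_N/L^3-e(\rho)|\le CL^{-1/4}$.*

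**LEMMA 8.2 (Expansion of the integrals).** *Let $h$ be as in Lemma 7.2. For every $P$ and every Schwartz function $A$,*
$$\int_{\mathbb R^{3l}}A(\mathbf p)h(\mathbf p,m)\,d\mathbf p=\sum_{-C\le n\le P}\ \sum_{k\le l/2}b_{nk}(A)\,m^n(\log m)^k+O(m^P),\qquad0<m<1 .$$
*The $n$ are integers, and the constant in the error is bounded by a Schwartz seminorm of $A$.*

*Proof of Theorem 2.1.* Let $M=J+9/2$. Choose the parameters in the following order.

1. Put $\tau=1/(10(J+1))$.
2. Choose $j_0$ such that $\sigma^{j_0}\le\varepsilon^M$.
3. Choose $K\ge4M+2\max_{j\le j_0}C_j$. This is possible because $C_j$ is independent of $K$ and $n_*$.
4. Choose $n_0$, $n_*$ and $j_*\ge j_0$ as in Section 6.

Given $\varepsilon_0$, set $R=\varepsilon_0^{-1+\tau}$ and $L=\varepsilon_0^{-K}$. Consider those $\varepsilon\in[\varepsilon_0,4\varepsilon_0]$ for which $N=\varepsilon^2L^3$ is an integer satisfying Condition 1. Theorems 5.3 and 6.2 and Lemma 8.1 give
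$$e(\varepsilon^2)=e_0+\dots+e_{j_0}+O(\varepsilon_0^M).$$

By Lemma 7.1, the diagrams with $l>J$ contribute $\lesssim\varepsilon^{J+23/5}$, which is $O(\varepsilon_0^M)$. To the others apply Lemmas 7.2 and 8.2. Since $mR$ is comparable to $\varepsilon_0^\tau$, a fixed number of terms gives an error $O(\varepsilon_0^M)$.

We have $\rho=\varepsilon^2$ and $m=\sqrt{2g}\,\varepsilon$. The quantities $g$, $R$ and $A$ do not vary with $\varepsilon$. The resulting function $F$ therefore lies in a space $\mathcal V$ of the required form, which is independent of $\varepsilon_0$.

The values of $\varepsilon$ considered so far have gaps of at most $C\varepsilon_0^{-3}L^{-3}$. Every $F\in\mathcal V$ satisfies $\sup|F'|\le C\varepsilon_0^{-1}\sup|F|$ on $[\varepsilon_0,4\varepsilon_0]$. Our $F$ is bounded at these values, so $|F|\le C$ and $|F'|\le C/\varepsilon_0$ on the whole interval. The function $e$ is Lipschitz by convexity. Hence the estimate extends to the whole interval. ∎

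## A Appendix

### A.1 Proof of Lemma 8.1

We use standard localization arguments (compare [R, BCS]). Let $s$ be comparable to $L^{1/2}$, with $L/s$ an integer.

Choose $\eta$ supported in $[-s,L+s]^3$, with $\sum_{k\in\mathbb Z^3}\eta(x+kL)^2=1$ and $|\nabla\eta|\le C/s$. Extend $\Psi$ periodically and multiply it by $\prod\eta(X_i)$. The result is a normalized Dirichlet state of energy at most $E_N+CN/s^2$. Tile space with copies separated by corridors of width 1. Since $e$ is Lipschitz, this gives $e(\rho)\le E_N/L^3+Cs/L$.

For the other direction, take the ground state of a much larger torus, at a density tending to $\rho$. Choose $0\le\eta\le1$ supported in a cube of side $s-1$, with $|\nabla\eta|\le Cs^{-1/2}$, and equal to 1 outside a boundary layer of width $s^{1/2}$. Localize the ground state in Fock space with $\eta$, so that its reduced density matrices are multiplied by $\eta$ in each variable.

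By translation invariance and $v\ge0$, the localized state has energy at most $e(\rho)s^3+Cs^2$. Its mean particle number is at least $\rho s^3(1-Cs^{-1/2})$. By Lemma 3.1 the second moment of that number is at most $Cs^6$.

Put independent copies in $(L/s)^3$ cubes of $\Lambda$. Their total particle number $N'$ satisfies $\mathbb E(N-N')_+\le CL^3s^{-1/2}$. By (2.1), $E_N\le E_{N'}+C(N-N')_+$. Taking expectations gives $E_N/L^3\le e(\rho)+Cs^{-1/2}$. ∎

### A.2 Proof of Lemma 8.2

We use Hepp's sectors [H] and the Mellin transform. Multiply each factor of $h$ by $m^2$, and call the resulting integral $I(m)$. Let $\eta$ be a smooth non-negative cutoff, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. For $\operatorname{Re}z>0$ consider
$$\tilde I(z)=\int_0^\infty m^z\eta(m^2)I(m)\,\frac{dm}m .$$

*Sectors.* Include $p_1,\dots,p_l$ among the forms $k_e$. For each ordering $x_1,x_2,\dots$ of the quantities $|k_e|$ and $m$, form $\prod_i\eta(x_i^2/x_{i+1}^2)$. Dividing by the sum over all orderings gives a partition of unity.

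Fix one ordering and go through it from the bottom. Keep $m$, and keep each form that is linearly independent of the earlier forms. Let $\varrho_0,\dots,\varrho_l$ be the magnitudes kept, with $\varrho_{i_0}=m$. Write the kept forms as $\varrho_i\theta_i$ with $\theta_i\in S^2$, and put
$$\varrho_i=t_it_{i+1}\cdots t_l .$$
On the support of the cutoff, $t_0,\dots,t_{l-1}$ are bounded.

Each form can be written as $k_e=\varrho_a\kappa_e(t,\theta)$, where $\varrho_a$ belongs to the last form kept at or before $k_e$. The function $\kappa_e$ is a polynomial, and $|\kappa_e|\ge c$ on the support. So the cutoff is smooth in $(t,\theta)$. With $a'=\max(a,i_0)$,
$$\omega(k_e)=\varrho_a\varrho_{a'}\,|\kappa_e|\Big((\varrho_a/\varrho_{a'})^2|\kappa_e|^2+(m/\varrho_{a'})^2\Big)^{1/2}.\tag{A.1}$$

This is a monomial in $t$ times a smooth positive function. These monomials are totally ordered by divisibility. Hence $\Omega$ and $\omega+k^2$ have the same form. Since $\beta k/k^2=m^2k/(\omega+k^2)$, each multiplier times $m^2$ is smooth up to the faces $t_i=0$.

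After integration over $\theta$, the sector contributes
$$\int_{[0,\infty)^{l+1}}\Phi(t)\prod_{i<i_0}t_i^{3i+3}\prod_{i\ge i_0}t_i^{z+3i}\ \prod_i\frac{dt_i}{t_i}.$$
Here $\Phi$ is smooth and rapidly decaying, and its seminorms are controlled by those of $A$.

*Parity.* For $i\ge i_0$, change the signs of $t_i$ and of all $\theta_a$ with $a\le i$. This leaves all forms $k_e$ and $m^2$ unchanged. It also leaves (A.1) unchanged, because $\varrho_a$ and $\varrho_{a'}$ change sign together. So the Taylor series of $\Phi$ in $t_i$ at zero has only even powers.

Integration by parts continues $\tilde I$ meromorphically, with rapid decay on vertical lines. The variable $t_i$ produces simple poles only where $z+3i\in\{0,-2,-4,\dots\}$. At a given integer $z$, only the indices $i$ with the parity of $z$ contribute. There are at most $\lfloor l/2\rfloor+1$ of them, and this bounds the order of the pole.

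Now shift the contour in the Mellin inversion formula to $\operatorname{Re}z=-P-1/2$. The residues give the expansion, and the remaining integral gives the error. ∎
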